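\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{fullpage, amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{HYPOTHESIS}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fu}{\mathfrak{u}}
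\newcommand{\fH}{\mathfrak{H}}
\newcommand{\alc}{\mathfrak{a}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\GSpin}{\operatorname{GSpin}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\lead}{\operatorname{lead}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}

\begin{document}

\title{$K$-types of multiplicity one for $p$-adic classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every irreducible smooth representation of a $p$-adic symplectic, special orthogonal, unitary or quaternionic unitary group contains some irreducible representation of a maximal compact subgroup exactly once, provided that $p$ is odd and prime to the order of the Weyl group. This is a $p$-adic counterpart of Vogan's multiplicity one theorem for lowest $K$-types, and it requires no genericity, temperedness or depth assumption. The main step is a multiplicity one theorem for affine Hecke algebras of classical type with arbitrary positive parameters, proved by applying Gelfand's trick to a filtered Schur algebra. We also show that the statement fails for general semisimple groups, even split ones: $\Spin_{15}$ has irreducible tempered representations in which every irreducible representation of every compact open subgroup has even multiplicity.
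\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

In \cite{Vog79}, David Vogan classified the irreducible admissible representations of a real semisimple group by their lowest $K$-types. A central point of his work is that these $K$-types occur with multiplicity one. It is natural to ask whether the same phenomenon exists over a $p$-adic field $F$:

\begin{quote}
\emph{Given an irreducible smooth representation $\pi$ of $G(F)$, is there an irreducible representation of a maximal compact subgroup that occurs exactly once in $\pi$?}
\end{quote}

We believe that this question is due to D.~Prasad. For $\GL_n$, a form of it is recorded as folklore in \cite{Yao18}, and the relevant $K$-types are those of Schneider and Zink \cite{SZ99}, see also \cite{Pyv18}. For other groups, positive answers are available for special classes of representations. Generic representations are covered by Rodier's approximation of Whittaker functionals \cite{Rod75}, and compactly induced representations of semisimple groups by Frobenius reciprocity. For Iwahori-spherical representations of split groups, one has the lowest $W$-types of Barbasch and Moy \cite{BM89, BM93}, which rest on the geometry of Kazhdan and Lusztig \cite{KL87}. To our knowledge, the question has remained open for arbitrary representations of symplectic, orthogonal and unitary groups.

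In this article, we answer it positively for all classical groups when $p$ is not too small, and negatively for semisimple groups in general.

\subsubsection*{Structure of this paper.}

Part \ref{part:Hecke} is purely algebraic. In Section \ref{sec:notation}, we attach a \emph{weight polynomial} to each representation of a classical Weyl group. These polynomials multiply under induction, hence so do their leading terms.

In Section \ref{sec:graded}, we show that the weight polynomial of a simple module over a graded Hecke algebra of type $A$ or $B$ has leading coefficient $1$. The order that we use does not depend on the parameters. This is essential, since we must later multiply polynomials coming from algebras with unrelated parameters. We also prove a finer statement for type $D$, which is needed for special orthogonal groups.

In Section \ref{sec:affine}, we use the reduction theorems of Lusztig and the scaling maps of Opdam and Solleveld to pass to affine Hecke algebras. We find that every simple module has a constituent of multiplicity one over one of two explicit finite Hecke subalgebras, see Theorem \ref{thm:affine}.

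In Part \ref{part:groups}, we return to $p$-adic groups. In Section \ref{sec:types}, we use the work of Adler, Fintzen, Mishra and Ohara to identify the Hecke algebra of a Bernstein block of a classical group, and to realize these two subalgebras on compact subgroups. In Section \ref{sec:counter}, which is independent of the preceding sections, we construct the counterexamples. The proof of the main theorem is completed in Section \ref{sec:main}.

\subsubsection*{Main result.}

The following summarizes Theorem \ref{thm:main}.

\begin{theorem*}
Let $F$ be a finite extension of $\QQ_p$, with $p$ odd.
\begin{enumerate}
\item[(i)] Let $G$ be a symplectic, special orthogonal, unitary or quaternionic unitary group over $F$, or an inner form of $\GL_n$. Assume that $p$ does not divide the order of the absolute Weyl group of $G$. Then every irreducible smooth representation $\pi$ of $G(F)$ contains an irreducible representation $\tau$ of some maximal compact subgroup with multiplicity one. Moreover, $\tau$ can be chosen to occur in no Bernstein component other than that of $\pi$.
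\item[(ii)] The split group $\Spin_{15}(F)$ has irreducible tempered representations in which every irreducible representation of every compact open subgroup has even multiplicity.
\end{enumerate}
\end{theorem*}

For inner forms of special linear groups, we show likewise that the least nonzero multiplicity can be arbitrarily large.

\subsubsection*{Additional comments.}

The functor used in Section \ref{sec:graded} is a form of the Drinfeld functor \cite{Dri86, Ara99, CGM14, Lu23}. Proposition \ref{prop:AB} corresponds under this functor to the highest weight theory of Yangians and reflection algebras \cite{MR02}, and Proposition \ref{prop:D} is modelled on the rank one case of Molev's classification \cite{Mol98}. Our proofs are direct and do not use these algebras.

The counterexamples build on the multiplicity two phenomenon of Labesse and Langlands \cite{LL79}, and on its use by Aubert, Baum, Plymen and Solleveld to produce a nontrivial $2$-cocycle for $\SL_5(D)$ \cite{ABPS17}. Related examples appear in \cite{Roc02, AP19, AFO25}.

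The assumption on the Weyl group in (i) serves only to ensure that $\pi$ contains a type of Kim and Yu. We do not treat the remaining representations for small $p$, nor the exceptional groups.

\part{Highest weights for Hecke algebras.} \label{part:Hecke}

\section{Notation and conventions.} \label{sec:notation}

All algebras and representations are over $\CC$. We say that a semisimple module \emph{has a simple constituent of multiplicity one} if some simple module occurs in it exactly once. We often use the following observation:
\begin{equation} \label{eq:principle}
\text{if $\dim \Hom(A, B) = 1$ for semisimple modules $A, B$, then both have such a constituent.}
\end{equation}
By Frobenius reciprocity, if a module induced from a semisimple subalgebra of a finite-dimensional semisimple algebra has such a constituent, then so does the inducing module.

\subsection{Classical Weyl groups.}

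Let $B_n = \{\pm 1\}^n \rtimes S_n$. Let $\delta$ be the character of $B_n$ that is trivial on $S_n$ and equals $-1$ on each change of a single sign.

Fix an integer $r$ at least as large as all the ranks under consideration, and let $E = \CC^{2r}$ with basis $e_1, \ldots, e_{2r}$. Set
\[
\sigma = \diag(1, -1, \ldots, 1, -1),
\]
and let $J$ be the involution exchanging $e_{2i-1}$ and $e_{2i}$ for all $i$. Then $J \sigma J = -\sigma$.

The group $B_n$ acts on $E^{\otimes n}$: the subgroup $S_n$ permutes the factors, and the $i$-th sign change acts by $\sigma$ on the $i$-th factor. The vector $(e_1 + e_2) \otimes \cdots \otimes (e_{2n-1} + e_{2n})$ generates the regular representation.

A \emph{weight} is an element $\mu \in \ZZ^{2r}$. We order weights lexicographically, and we write $\mu'$ for the weight obtained by exchanging $\mu_{2i-1}$ and $\mu_{2i}$ for all $i$. Let $1_\mu$ be the projector of $E^{\otimes n}$ onto its $\mu$-weight space for the diagonal torus. It commutes with $B_n$.

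\subsection{Weight polynomials.}

\begin{definition}
Let $U$ be a nonzero finite-dimensional representation of a subgroup $\Gamma \subset B_n$. Its \emph{weight polynomial} is
\[
P_U = \sum_\mu \dim \left( 1_\mu E^{\otimes n} \otimes U \right)^\Gamma z^\mu \in \ZZ[z_1, \ldots, z_{2r}].
\]
It is nonzero. We write $\lead P_U$ for its largest exponent, and we call $P_U$ \emph{monic} if the corresponding coefficient is $1$.
\end{definition}

By \eqref{eq:principle}, if $P_U$ is monic, then $U$ has a simple constituent of multiplicity one. Furthermore,
\begin{equation} \label{eq:rules}
P_{\Ind U} = P_U, \qquad P_{U_1 \boxtimes U_2} = P_{U_1} P_{U_2}, \qquad P_{U \otimes \delta} = P_U',
\end{equation}
where $P'$ is obtained from $P$ by replacing each $z^\mu$ with $z^{\mu'}$. The first identity, for induction to a larger subgroup of $B_n$, is Frobenius reciprocity. The second, for $\Gamma_1 \times \Gamma_2 \subset B_{n_1 + n_2}$, is clear. The third holds because $J^{\otimes n}$ intertwines $E^{\otimes n}$ and $E^{\otimes n} \otimes \delta$.

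\section{Graded Hecke algebras of classical type.} \label{sec:graded}

Let $W$ be $S_n$ or $B_n$, with simple reflections $s_i = (i, i+1)$ for $i < n$ and, in the second case, the last sign change $s_n$. Given $k, k' \in \CC$, the graded Hecke algebra is $\bH = \CC[v_1, \ldots, v_n] \otimes \CC[W]$, with relations
\[
s_i f - s_i(f) s_i = k\, \frac{f - s_i(f)}{v_i - v_{i+1}} \quad (i < n), \qquad s_n f - s_n(f) s_n = k'\, \frac{f - s_n(f)}{v_n}.
\]
It is finite over its center, so its simple modules are finite-dimensional. It is filtered by the degree in the $v_i$, and $\gr \bH = \CC[v_1, \ldots, v_n] \rtimes W$. The relations for linear $f$ show that
\[
w^* = w^{-1}, \qquad v_i^* = v_i
\]
defines an anti-involution of $\bH$.

\subsection{The Schur algebra.}

Let $e = |W|^{-1} \sum_{w} w \otimes w$ and
\[
\bS = e \left( \End(E^{\otimes n}) \otimes \bH \right) e.
\]
Given an $\bH$-module $\bM$, the space $N(\bM) = e(E^{\otimes n} \otimes \bM)$ is an $\bS$-module. The functor $N$ is a Morita equivalence followed by an idempotent truncation, and it kills no nonzero module. Therefore it sends simple modules to simple modules, and non-isomorphic ones to non-isomorphic ones.

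The projectors $1_\mu$ define orthogonal idempotents of $\bS$, and $\dim 1_\mu N(\bM)$ is the coefficient of $z^\mu$ in $P_{\bM} := P_{\bM|_W}$. The algebra $\bS$ inherits a filtration. It also inherits an anti-involution $*$, given by transposition on the first factor, which fixes every $1_\mu$.

\subsubsection{The associated graded algebra.}

Let $\g$ be the associative algebra spanned by the matrices $E_{ab}(f)$ with a single nonzero entry $f \in \CC[v]$ in position $(a,b)$, where $1 \leq a, b \leq 2r$. When $W = B_n$, we require that $f(-v) = (-1)^{a-b} f(v)$. Then $x \mapsto xe$ identifies
\[
(\g^{\otimes n})^{S_n} = \left( \End(E^{\otimes n}) \otimes \CC[v_1, \ldots, v_n] \right)^W \xrightarrow{\sim} \ol{\bS} := \gr \bS.
\]
Under this identification, $*$ is induced by the transposition $E_{ab}(f) \mapsto E_{ba}(f)$.

Given $X \in \g$, let $X_j \in \g^{\otimes n}$ denote $X$ placed in the $j$-th factor. The map $X \mapsto X_1 + \cdots + X_n$ respects brackets, hence extends to a homomorphism
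\begin{equation} \label{eq:Ug}
U(\g) \longrightarrow \ol{\bS}.
\end{equation}
This map is surjective. Indeed, $\ol{\bS}$ is spanned by the elements $X^{\otimes n} = X_1 \cdots X_n$, and each of them is a polynomial in the power sums $X_1^m + \cdots + X_n^m$. We use the same letter for an element of $U(\g)$ and for its image.

Write $\g = \n^- \oplus \h \oplus \n^+$ for the decomposition into strictly lower triangular, diagonal and strictly upper triangular matrices. The subalgebra $\h$ is abelian, is fixed pointwise by $*$ and commutes with each $1_\mu$. For $a < b$, the element $E_{ab}(f)$ strictly raises weights. Hence, if $\ol{I}$ is an ideal containing $1_\nu$ for all $\nu > \mu$, then
\begin{equation} \label{eq:raise}
\n^+ 1_\mu \subset \ol{I} \qquad \text{and} \qquad 1_\mu \n^- \subset \ol{I}.
\end{equation}

\subsubsection{Gelfand's trick for filtered algebras.}

\begin{lemma} \label{lma:Gelfand}
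Let $S = \bigcup_{m \geq 0} S_{\leq m}$ be a filtered algebra with an anti-involution $*$ preserving the filtration. Let $1_\mu$ and $(1_\nu)_\nu$ be $*$-fixed idempotents in $S_{\leq 0}$. Let $I \subset S$ and $\ol{I} \subset \gr S$ be the two-sided ideals generated by the $1_\nu$. Assume that $*$ acts trivially on $1_\mu (\gr S / \ol{I}) 1_\mu$. Then $\dim 1_\mu N \leq 1$ for every finite-dimensional simple $S$-module $N$ killed by all the $1_\nu$.
\end{lemma}

\begin{proof}
Give $B = 1_\mu (S/I) 1_\mu$ the induced filtration. Since $\gr I \supset \ol{I}$, the algebra $\gr B$ is a quotient of $1_\mu (\gr S / \ol{I}) 1_\mu$. If $0 \neq b \in B$ satisfied $b^* = -b$, then its symbol would be both fixed and negated by $*$. Therefore the anti-involution $*$ is trivial on $B$, and $B$ is commutative. Finally, $1_\mu N$ is zero or a finite-dimensional simple $B$-module.
\end{proof}

\subsection{Types $A$ and $B$.}

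\begin{proposition} \label{prop:AB}
For all parameters $k, k'$ and every simple $\bH$-module $\bM$, the polynomial $P_{\bM}$ is monic.
\end{proposition}

\begin{proof}
Let $\mu = \lead P_{\bM}$ and let $\ol{I} \subset \ol{\bS}$ be generated by the $1_\nu$ with $\nu > \mu$. By \eqref{eq:Ug} and the Poincar\'e--Birkhoff--Witt theorem, we have $\ol{\bS} = U(\n^-) U(\h) U(\n^+)$. By \eqref{eq:raise}, the algebra $1_\mu (\ol{\bS} / \ol{I}) 1_\mu$ is the image of $1_\mu U(\h)$, on which $*$ is trivial. We conclude by applying Lemma \ref{lma:Gelfand} to $N(\bM)$.
\end{proof}

\subsection{Type $D$.}

Assume now that $W = B_n$ and $k' = 0$. Then $\theta(w) = \delta(w) w$ and $\theta(v_i) = v_i$ define an involution $\theta$ of $\bH$, whose fixed subalgebra is the graded Hecke algebra of type $D_n$. By \eqref{eq:rules}, the twist $\bM^\theta$ of a module $\bM$ has weight polynomial $P_{\bM}'$.

\begin{proposition} \label{prop:D}
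Let $\bM$ be a simple $\bH$-module with $\bM^\theta \not\cong \bM$. Then $\lead P_{\bM} \neq \lead P'_{\bM}$.
\end{proposition}

\begin{proof}
The automorphism $\mathrm{Ad}(J^{\otimes n}) \otimes \theta$ fixes $e$, since the two signs cancel. It defines an involution of $\bS$, again denoted $\theta$. This involution commutes with $*$, sends $1_\mu$ to $1_{\mu'}$, and acts on $\ol{\bS}$ through conjugation by $J$ on $\g$.

Form the crossed product $\bS^+ = \bS \oplus \bS \theta$, where $\theta$ has degree $0$ and $\theta^* = \theta$. The twist of $N(\bM)$ by $\theta$ is $N(\bM^\theta) \not\cong N(\bM)$. Therefore $N^+ = N(\bM) \oplus N(\bM^\theta)$ is a simple $\bS^+$-module. Let $\mu = \lead(P_{\bM} + P'_{\bM})$. We must show that $\dim 1_\mu N^+ = 1$.

Let $\ol{I} \subset \gr \bS^+$ be generated by the $1_\nu$ with $\nu > \mu$, and write $\equiv$ for congruence modulo $\ol{I}$. By Lemma \ref{lma:Gelfand}, it suffices to prove that $*$ is trivial on
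\[
\ol{B} = 1_\mu (\gr \bS^+ / \ol{I}) 1_\mu,
\]
which is the image of $1_\mu \ol{\bS} 1_\mu \oplus 1_\mu \ol{\bS} 1_{\mu'} \theta$. As in the previous proof, the first summand has the same image as $1_\mu U(\h)$. We denote this image by $\ol{B}_0$.

\emph{Step 1: Generators for the second summand.} For $1 \leq i \leq r$, $g \in \CC[v]$ odd and $f \in \CC[v]$ even, set
\[
E_i(g) = E_{2i-1, 2i}(g), \qquad F_i(g) = E_{2i, 2i-1}(g), \qquad H_i(f) = E_{2i-1, 2i-1}(f) - E_{2i, 2i}(f).
\]
Let $\fe$ and $\ff$ be the abelian subalgebras spanned by the $E_i(g)$ and the $F_i(g)$, respectively. Let $\fu \subset \n^+$ consist of the matrices that vanish on the $2 \times 2$ diagonal blocks. Then $\n^+ = \fe \oplus \fu$ and $\theta(\n^+) = \ff \oplus \fu$. Since $\ol{I}$ is stable under $\theta$, the inclusions \eqref{eq:raise} yield
\begin{equation} \label{eq:kill}
1_\mu \n^- \equiv 0, \qquad \fu\, 1_{\mu'} \equiv 0, \qquad 1_\mu \ff \equiv 0, \qquad \ff\, 1_{\mu'} \equiv 0.
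\end{equation}
From $\ol{\bS} = U(\n^-) U(\h) U(\fe) U(\fu)$, we obtain $1_\mu \ol{\bS} 1_{\mu'} \equiv 1_\mu U(\h) U(\fe) 1_{\mu'}$.

A monomial of $U(\fe)$ takes the weight $\mu'$ to $\mu$ only if, for each $i$, it has exactly $d_i = \mu_{2i-1} - \mu_{2i}$ factors of the form $E_i(g)$. If some $d_i$ is negative, then $\ol{B} = \ol{B}_0$ and we are done. Otherwise, set
\[
\Pi = \prod_{i=1}^r E_i(v)^{d_i}, \qquad b = 1_\mu \Pi 1_{\mu'} \theta \in \ol{B}.
\]
The monomials in question span $\bigotimes_i \mathrm{Sym}^{d_i}(v \CC[v^2])$. Identify $\mathrm{Sym}^d(v \CC[v^2])$ with
\[
t_1 \cdots t_d\, \CC[t_1^2, \ldots, t_d^2]^{S_d}.
\]
Then $\mathrm{ad}\, E_{2i-1, 2i-1}(f)$ acts on the $i$-th factor as multiplication by $f(t_1) + \cdots + f(t_{d_i})$. Since power sums generate the symmetric polynomials, all these monomials lie in $U(\h) \Pi U(\h)$. Therefore
\begin{equation} \label{eq:generate}
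\ol{B} = \ol{B}_0 + \ol{B}_0\, b\, \ol{B}_0.
\end{equation}

\emph{Step 2: The element $b$ commutes with $\ol{B}_0$.} We must show that
\begin{equation} \label{eq:commute}
1_\mu \left( h \Pi - \Pi\, \theta(h) \right) 1_{\mu'} \equiv 0 \qquad \text{for all } h \in \h.
\end{equation}
If $\theta(h) = h$, then $h$ is scalar on each diagonal block and commutes with $\Pi$. It remains to treat $h = H_i(f)$, for which $\theta(h) = -h$. When $f = 1$, the claim holds because $H_i(1)$ acts by $d_i$ in weight $\mu$ and by $-d_i$ in weight $\mu'$.

Otherwise, by linearity, we may assume that $f = gv$ with $g$ odd. Write $X = E_i(v)$, $H = H_i(f)$ and $d = d_i$. We have $[X, F_i(g)] = H$, and $[H, X] = 2E_i(fv)$ commutes with $X$. Hence $X^m H X^{d-m}$ is an affine function of $m$, and
\[
[X^{d+1}, F_i(g)] = \sum_{m=0}^{d} X^m H X^{d-m} = \frac{d+1}{2} \left( H X^d + X^d H \right).
\]
The elements $E_j(v)$ with $j \neq i$ commute with all the terms above. Multiplying by them, we get
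\[
\frac{d+1}{2}\, 1_\mu (H \Pi + \Pi H) 1_{\mu'} = 1_\mu [X \Pi, F_i(g)] 1_{\mu'} \equiv 0
\]
by the last two relations of \eqref{eq:kill}. This proves \eqref{eq:commute}.

\emph{Step 3: Conclusion.} We have $E_i(v)^* = F_i(v)$ and $\theta(F_i(v)) = E_i(v)$. Therefore
\[
b^* = \theta\, 1_{\mu'} \Pi^* 1_\mu = 1_\mu \Pi 1_{\mu'} \theta = b.
\]
By \eqref{eq:generate} and Step 2, the algebra $\ol{B}$ is generated by commuting $*$-fixed elements. Hence $*$ is trivial on $\ol{B}$.
\end{proof}

\section{Affine Hecke algebras of classical type.} \label{sec:affine}

\subsection{Definitions.} \label{subsec:definitions}

Consider a group of the form
\begin{equation} \label{eq:Wplus}
\cW^+ = \prod_c \ZZ^{n_c} \rtimes W_c = X \rtimes W, \qquad W_c = S_{n_c} \text{ or } B_{n_c},
\end{equation}
acting on $\cA = \prod_c \RR^{n_c}$. On a factor $\RR^{n}$, its reflecting hyperplanes are given by $x_i - x_j \in \ZZ$ and, when $W_c = B_n$, also by $x_i + x_j \in \ZZ$ and $2x_i \in \ZZ$. We take as base alcove $\alc$ the product of the sets
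\[
\{x_1 > \cdots > x_n > x_1 - 1\} \quad (W_c = S_n), \qquad \{\tfrac12 > x_1 > \cdots > x_n > 0\} \quad (W_c = B_n).
\]
Its closure contains the points $y_0 = (0, \ldots, 0)$ and $y_1 = (\frac12, \ldots, \frac12)$.

Let $q$ be a $\cW^+$-invariant function from the reflections of $\cW^+$ to $\RR_{>0}$. The affine Hecke algebra $\HH^+ = \HH^+(q)$ has a basis $(T_w)_{w \in \cW^+}$, with $T_v T_w = T_{vw}$ when lengths add and $(T_s - q_s)(T_s + 1) = 0$ for $s$ simple. It is a tensor product of algebras of type $\GL_n$ and of three-parameter algebras of type $\wt{C}_n$.

Let $d$ be a character of $\cW^+$ that is trivial on $X$ and equals $1$ or $\delta$ on each $W_c$. We assume the following:

\begin{hypothesis} \label{hyp:d}
If $s$ is a reflection with $d(s) = -1$, then $q_s = 1$.
\end{hypothesis}

Then $\theta(T_w) = d(w) T_w$ is an automorphism of $\HH^+$. Let $\cW = \ker d$, and let $\HH$ be the subalgebra spanned by the $T_w$ with $w \in \cW$. For $y \in \{y_0, y_1\}$, the stabilizer $\cW^+_y$ is generated by simple reflections. We denote by $\HH^+_y$ and $\HH_y$ the subalgebras spanned by the $T_w$ with $w$ in $\cW^+_y$ and in $\cW_y = \cW \cap \cW_y^+$, respectively. They are finite-dimensional, and they are semisimple because $q$ is positive.

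\subsubsection{Parameters equal to $1$.}

Let $\fH$ be the set of reflecting hyperplanes on which $q \neq 1$, and let $W_{\mathrm{aff}} \subset \cW$ be generated by the corresponding reflections. Let $C$ be the chamber of $\fH$ containing $\alc$, and let $\Omega$ be its stabilizer in $\cW$. Thus $\cW = \Omega \ltimes W_{\mathrm{aff}}$. The following is well known, and we include the short proof.

\begin{lemma} \label{lma:parameter one}
There is an isomorphism $\HH \cong \CC[\Omega] \ltimes \HH(W_{\mathrm{aff}}, q)$ matching the standard bases.
\end{lemma}

\begin{proof}
Let $\ell'(w)$ be the number of hyperplanes of $\fH$ that separate $\alc$ from $w\alc$. For a simple reflection $s$, we have $T_v T_s = T_{vs}$ if $q_s = 1$ or if $\ell'(vs) > \ell'(v)$. By induction on the length of $w$, we get $T_v T_w = T_{vw}$ whenever $\ell'(vw) = \ell'(v) + \ell'(w)$.

Let $t$ be the reflection in a wall of $C$. Choose an alcove $v\alc \subset C$ adjacent to this wall. Then $t = vsv^{-1}$ with $s$ simple and $\ell'(v) = 0$. Hence $T_t = T_v T_s T_v^{-1}$, which satisfies the quadratic relation with parameter $q_t = q_s$. These are the defining relations of the right-hand side.
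\end{proof}

\subsection{Reduction and scaling.}

Let $u : X \to S^1$ be a unitary character. Up to conjugation by $W$, its stabilizer $W_u$ is a product of standard subgroups. Namely, a factor $W_c = B_{n_c}$ contributes
\begin{equation} \label{eq:Wu}
B_a \times B_b \times S_{m_1} \times \cdots \times S_{m_l},
\end{equation}
where $a$ and $b$ count the coordinates of $u$ equal to $1$ and to $-1$, respectively. A factor $W_c = S_{n_c}$ contributes only symmetric groups. We always choose $u$ in this form.

Let $\bH_u$ be the tensor product of the graded Hecke algebras of these groups, with the following parameters. For each $c$, the parameter $k$ is the value of $\log q$ on the transpositions of $W_c$. If $q_0$ and $q_{1/2}$ are the values of $q$ on the hyperplanes $x_i = 0$ and $x_i = \frac12$, then $k' = \frac12 \log(q_0 q_{1/2})$ for $B_a$ and $k' = \frac12 \log(q_0/q_{1/2})$ for $B_b$. In particular, both values of $k'$ vanish when $d$ is nontrivial on $W_c$. Hence $d$ defines an automorphism $\theta$ of $\bH_u$.

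\begin{theorem}[Lusztig, Opdam, Solleveld] \label{thm:scaling}
Let $M$ be a simple $\HH^+$-module. There exist a character $u$, a simple $\bH_u$-module $\bM$, and $\HH^+(q^\epsilon)$-module structures $M_\epsilon$ on the space $M$ for $0 \leq \epsilon \leq 1$, such that:
\begin{enumerate}
\item[(i)] $M$ is determined up to isomorphism by $(u, \bM)$;
\item[(ii)] $M_1 = M$, and the action of each $T_w$ is continuous in $\epsilon$;
\item[(iii)] $M_0 \cong \Ind_{X \rtimes W_u}^{\cW^+} \left( u \otimes \bM|_{W_u} \right)$;
\item[(iv)] the pair attached to $M^\theta$ is $(u, \bM^\theta)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The pair $(u, \bM)$ and part (i) are provided by the reduction theorems of \cite[Sections 8--9]{Lus89}, in the form given in \cite[Section 2.1]{Sol12}. The family $M_\epsilon$ and part (ii) are \cite[Introduction, Theorem 4]{Sol12}, which extends \cite{Opd04} to $\epsilon = 0$. We recall the formulas from which (iii) and (iv) are read off.

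In the Bernstein presentation, $\HH^+$ contains $\CC[X]$. It embeds in $\CC(X) \rtimes W$ by
\begin{equation} \label{eq:intertwiner}
T_s + 1 = (1 + \iota_s)\, q_s c_\alpha
\end{equation}
for each simple reflection $s = s_\alpha$ of $W$. Here $\iota_w$ denotes the element $w$ of the crossed product, and $c_\alpha$ is the Macdonald $c$-function. Decompose $M = \bigoplus_{u' \in Wu} M[u']$ according to the unitary parts of the weights of $X$. On $M[u']$, an element $x \in X$ acts as $u'(x) \exp(v_x)$, where $v_x$ has real eigenvalues.

The module $M_\epsilon$ is obtained by letting $x$ act as $u'(x) \exp(\epsilon v_x)$ and replacing $q$ with $q^\epsilon$ in \eqref{eq:intertwiner}, with the $\iota_s$ unchanged. This multiplies $T_s + 1$ by a function of $v$ that is analytic and invertible at real points, so it defines an operator on $M$.

As $\epsilon \to 0$, the function $q_s c_\alpha$ tends to $1 + k_\alpha / v_\alpha$ if $s_\alpha u' = u'$, where $k_\alpha$ is the graded parameter above, and to $1$ otherwise. Any simple reflection $s_\beta$ of $W_u$ is conjugate to a simple reflection of $W$ along a gallery that crosses no wall of $W_u$. Therefore, at $\epsilon = 0$, it acts on $M[u]$ by
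\[
s_\beta + 1 = (1 + \iota_{s_\beta})(1 + k_\beta / v_\beta).
\]
This is the formula that defines Lusztig's module $\bM = M[u]$. Since $X$ acts on the summands of $M_0$ by the distinct characters $u'$, part (iii) follows.

Finally, if $d(s) = -1$, then $c_\alpha = 1$ and $T_s = \iota_s$. Thus $\theta$ fixes $\CC(X)$ and sends $\iota_w$ to $d(w) \iota_w$, which gives (iv).
\end{proof}

\begin{lemma} \label{lma:Tits}
Let $y \in \{y_0, y_1\}$. If $M_0|_{\cW_y}$ has a simple constituent of multiplicity one, then so does $M|_{\HH_y}$. The same holds for $\cW_y^+$ and $\HH_y^+$.
\end{lemma}

\begin{proof}
This is the deformation argument of Tits. The algebras $A_\epsilon = \HH_y(q^\epsilon)$ form a continuous family of semisimple algebras. A complete system of orthogonal primitive idempotents $f_j$ extends continuously to nearby $\epsilon$. It remains primitive, since $\dim f_j A_\epsilon f_j$ is locally constant. The ranks of the $f_j$ on $M_\epsilon$ are the multiplicities of the simple modules, and they are locally constant as well.
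\end{proof}

\subsection{Multiplicity one for affine Hecke algebras.}

\begin{theorem} \label{thm:affine}
Assume Hypothesis \ref{hyp:d} and let $M$ be a simple $\HH$-module. For at least one $y \in \{y_0, y_1\}$, the restriction $M|_{\HH_y}$ has a simple constituent of multiplicity one. If $d = 1$, this holds for both.
\end{theorem}

\begin{proof}
Let $M^+$ be a simple $\HH^+$-module containing $M$, and let $u$, $\bM$ and $M^+_\epsilon$ be attached to it by Theorem \ref{thm:scaling}. The module $\bM$ is a tensor product of simple modules over the factors of $\bH_u$. Given $c$, let $P_{c,+}$ and $P_{c,-}$ be the weight polynomials of the modules corresponding to $B_a$ and $B_b$ in \eqref{eq:Wu}. We set them equal to $1$ when these groups are absent. Let $Q_c$ be the product of the weight polynomials of the modules corresponding to the symmetric groups.

For $i = 0, 1$, identify $W$ with $\cW^+_{y_i}$ by $w \mapsto (y_i - w y_i, w)$. This identification respects $d$. By Theorem \ref{thm:scaling} (iii), the restriction of $M_0^+$ to $\cW^+_{y_i}$ becomes
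\[
U_i = \Ind_{W_u}^{W} (\chi_i \otimes \bM), \qquad \chi_i(w) = u(y_i - w y_i).
\]
Here $\chi_0 = 1$, while $\chi_1$ equals $\delta$ on each $B_b$ and is trivial on the other factors of $W_u$. Write $U_i = \boxtimes_c\, U_{i,c}$. Then \eqref{eq:rules} gives
\begin{equation} \label{eq:two vertices}
P_{U_{0,c}} = P_{c,+}\, P_{c,-}\, Q_c, \qquad P_{U_{1,c}} = P_{c,+}\, P'_{c,-}\, Q_c.
\end{equation}
The twist by $\delta$ of a simple module with parameters $(k, k')$ is a simple module with parameters $(k, -k')$. Hence all the factors in \eqref{eq:two vertices} are monic, by Proposition \ref{prop:AB}.

For representations of $W$, we define weight polynomials with a separate set of variables for each $c$, and we order all the variables lexicographically, one set after the other. Then $P_{U_i} = \prod_c P_{U_{i,c}}$ is monic. By Lemma \ref{lma:Tits}, the restriction of $M^+$ to $\HH^+_{y_i}$ has a simple constituent of multiplicity one for both $i$. This proves the theorem when $d = 1$.

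Assume now that $d \neq 1$. Choose a simple reflection $s \in \cW^+_{y_0}$ with $d(s) = -1$. Then $T_s^2 = 1$ and $\HH^+ = \HH \oplus T_s \HH$. Clifford theory leaves two cases.

\emph{Case 1: $(M^+)^\theta \cong M^+$.} Then $M^+ = \HH^+ \otimes_{\HH} M = \HH^+_{y_0} \otimes_{\HH_{y_0}} M$. The result for $y_0$ follows from the previous paragraphs and Frobenius reciprocity.

\emph{Case 2: $(M^+)^\theta \not\cong M^+$.} Then $M = M^+|_{\HH}$. By Theorem \ref{thm:scaling} (i) and (iv), we have $\bM^\theta \not\cong \bM$. Hence there is an index $c$, with $d|_{W_c} = \delta$, such that the module corresponding to $B_a$ or to $B_b$ is not isomorphic to its twist by $\theta$. By Proposition \ref{prop:D}, the two vectors
\[
\gamma_\pm = \lead P_{c,\pm} - \lead P'_{c,\pm} \in \ZZ^{2r}
\]
are not both zero. On the other hand, $Q_c' = Q_c$, because $\delta$ is trivial on symmetric groups. Thus \eqref{eq:two vertices} gives
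\[
\lead P_{U_{0,c}} - \lead P'_{U_{0,c}} = \gamma_+ + \gamma_-, \qquad \lead P_{U_{1,c}} - \lead P'_{U_{1,c}} = \gamma_+ - \gamma_-.
\]
Choose $i$ for which this difference is nonzero. The monic polynomials $P_{U_i}$ and $P_{U_i \otimes d}$ have distinct leading exponents, so their sum is monic. It is the weight polynomial of
\[
U_i \oplus (U_i \otimes d) = \Ind_{\cW_{y_i}}^{\cW^+_{y_i}} \left( M_0^+|_{\cW_{y_i}} \right).
\]
By Frobenius reciprocity, $M_0^+|_{\cW_{y_i}}$ has a simple constituent of multiplicity one. We conclude with Lemma \ref{lma:Tits}.
\end{proof}

\begin{remark}
One vertex does not suffice when $d \neq 1$. Take $W = B_3$, $q = 1$, $d = \delta$ and $u = (1, -1, z)$ with $z \neq \pm 1$. Induce $u \otimes (1 \boxtimes \delta)$ from $X \rtimes (B_1 \times B_1)$ to $\cW^+$. The result remains irreducible over $\cW$, and its restriction to $\cW_{y_0} \cong S_4$ is twice the sum of the two irreducible representations of dimension $3$.
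\end{remark}

\part{$K$-types of $p$-adic groups.} \label{part:groups}

From now on, $F$ is a finite extension of $\QQ_p$ with $p$ odd, uniformizer $\varpi$ and residue field $k_F$. All buildings are extended Bruhat--Tits buildings unless stated otherwise, so the stabilizer $G(F)_y$ of a point $y$ is compact and open.

\section{Types for classical groups.} \label{sec:types}

By a \emph{classical group}, we mean either an inner form of $\GL_n$, or the identity component $G$ of the isometry group $G^+$ of a nondegenerate $\pm$-Hermitian space $V$ over $F$, over a quadratic extension, or over the quaternion division algebra. In the first case, we set $G^+ = G$. We have $G(F) = G^+(F)$ unless $V$ is a quadratic space over $F$, in which case $G(F)$ is the kernel of the determinant. Since $p$ is odd, $G$ splits over a tame extension.

\begin{hypothesis} \label{hyp:p}
The prime $p$ does not divide the order of the absolute Weyl group of $G$.
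\end{hypothesis}

\subsection{Kim--Yu types and their Hecke algebras.} \label{subsec:AFMO}

Let $\pi$ be an irreducible smooth representation of $G(F)$. Under Hypothesis \ref{hyp:p}, Fintzen's theorem \cite{Fin21a} shows that its Bernstein component admits one of the types of Kim and Yu \cite{KY17}. Such a type comes with the following depth-zero data:
\begin{itemize}
\item a twisted Levi subgroup $G^0 \subset G$ and a Levi subgroup $M^0 \subset G^0$;
\item a point $x_0$ of the building of $M^0$, whose image $[x_0]$ in the reduced building is a vertex;
\item an irreducible representation $\rho^0$ of $K^0 := M^0(F)_{x_0}$, in which we incorporate the quadratic twist of \cite{AFMO24b}.
\end{itemize}
Let $A$ be the maximal split central torus of $M^0$, and view $\cA = x_0 + X_*(A) \otimes \RR$ inside the building of $G$. Let $\mathcal{N}$ be the group of elements of $G^0(F)$ that normalize $M^0$, fix $[x_0]$ and preserve the class of $\rho^0$. The group $\cW(\rho^0) = \mathcal{N} / K^0$ acts on $\cA$.

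The following is proved in \cite[Sections 3--5]{AFMO24a} and \cite[Section 4]{AFMO24b}. It extends the work of Morris \cite{Mor93} in depth zero.

\begin{theorem}[Adler--Fintzen--Mishra--Ohara] \label{thm:AFMO}
There is a dense open subset $\cA_{\mathrm{gen}} \subset \cA$ containing $x_0$ and, for each $x \in \cA_{\mathrm{gen}}$, a type $(K_x, \rho_x)$ for the Bernstein component of $\pi$, with $K_x \subset K^0 \cdot G(F)_{x,0}$. They have the following properties.
\begin{enumerate}
\item[(i)] The algebra $\End_{G(F)}(\ind_{K_x}^{G(F)} \rho_x)$ has a basis $(\Phi_w^x)_{w \in \cW(\rho^0)}$, where $\Phi^x_w$ is supported on the double coset of $w$.
\item[(ii)] There are a set $\fH$ of hyperplanes in $\cA$, called relevant, and a function $q : \fH \to \RR_{>1}$, both determined by the depth-zero data. The reflections in these hyperplanes generate a normal subgroup $W_{\mathrm{aff}}$ of $\cW(\rho^0)$. If $\Omega$ is the stabilizer of the chamber of $\fH$ containing $x_0$, then the $\Phi_w^{x_0}$ form the standard basis of an algebra
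\[
\CC[\Omega, \mu] \ltimes \HH(W_{\mathrm{aff}}, q).
\]
The class of the $2$-cocycle $\mu$ is the restriction to $\Omega$ of the obstruction to extending $\rho^0$ to $\mathcal{N}$.
\item[(iii)] If $x$ lies in the same chamber of $\fH$ as $x_0$, there is an isomorphism $\ind \rho_{x_0} \to \ind \rho_x$ that carries $\Phi^{x_0}_w$ to $\Phi^x_w$ for all $w$.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (iii) is contained in the construction of the basis. In \emph{loc.\ cit.}, one has $\Phi_w^x = c_w \Theta_{w^{-1}x|x}$, where $c_w$ is transport by $w$ and $\Theta_{x'|x} : \ind \rho_x \to \ind \rho_{x'}$ is the normalized intertwining operator. These satisfy $\Theta_{wx'|wx}\, c_w = c_w \Theta_{x'|x}$, as well as $\Theta_{x''|x'} \Theta_{x'|x} = \Theta_{x''|x}$ whenever no relevant hyperplane is crossed twice. Hence $\Theta_{x|x_0}$ is invertible, and
\[
\Theta_{x|x_0} \Phi_w^{x_0} = c_w \Theta_{w^{-1}x|x_0} = \Phi_w^x \Theta_{x|x_0}.
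\]
\end{remark}

\subsection{The case of classical groups.}

\begin{proposition} \label{prop:classical}
Let $G$ be a classical group. There are coordinates on $\cA$ and a triple $(\cW^+, q, d)$ as in Section \ref{subsec:definitions}, satisfying Hypothesis \ref{hyp:d}, such that $\cW(\rho^0) = \cW$. Moreover, after rescaling the $\Phi_w^x$ independently of $x$, the map $T_w \mapsto \Phi_w^x$ is an isomorphism
\[
\HH \xrightarrow{\sim} \End_{G(F)} \left( \ind_{K_x}^{G(F)} \rho_x \right)
\]
for all $x \in \alc \cap \cA_{\mathrm{gen}}$, and the $\HH$-module $\Hom_{K_x}(\rho_x, \pi)$ does not depend on such $x$.
\end{proposition}

\begin{proof}
\emph{Step 1: The group $M^0$.} The group $G^0$ is the centralizer in $G$ of a torus. Let $G^{0+}$ be the centralizer of this torus in $G^+$. Decomposing $V$ under the torus, we see that $G^{0+}(F)$ is a product of general linear groups over division algebras, of unitary groups for quadratic extensions of fields, and of the isometry group of the subspace fixed by the torus.

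In each general linear factor, $M^0$ is cut out by a decomposition $\bigoplus_j Y_j$. In each of the other factors, it is cut out by an orthogonal decomposition $V' \oplus \bigoplus_j (Y_j \oplus Y_j^*)$ with $Y_j$ and $Y_j^*$ totally isotropic. We may assume that $V'$ is not a split quadratic plane. Thus
\[
M^0 = U' \times \prod_j \GL(Y_j), \qquad K^0 = K' \times \prod_j K_j, \qquad \rho^0 = \rho' \boxtimes \left( \boxtimes_j\, \rho_j \right),
\]
where $U'$ has anisotropic center and $K_j$ is a maximal compact subgroup of $\GL(Y_j)$. The space $\cA$ is a product of lines, one for each $j$.

\emph{Step 2: The group $\mathcal{N}$.} Define $\mathcal{N}^+ \subset G^{0+}(F)$ in the same way as $\mathcal{N}$. Its elements permute the spaces $Y_j$ and $Y_j^*$. Group the indices $j$ into orbits $c$ under $\mathcal{N}^+$, of sizes $n_c$. After exchanging some $Y_j$ with $Y_j^*$, we may identify all the triples $(Y_j, K_j, \rho_j)$ in an orbit with a single triple $(Y_c, K_c, \rho_c)$.

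Let $\mathcal{N}_c$ be the stabilizer of $(K_c, \rho_c)$ in $\GL(Y_c)$ if $Y_c$ belongs to a general linear factor. Otherwise, let it be the stabilizer in the group of isometries of $Y_c \oplus Y_c^*$ that preserve or exchange the two summands. Then
\begin{equation} \label{eq:wreath}
\mathcal{N}^+ = \mathcal{N}' \times \prod_c \mathcal{N}_c \wr S_{n_c},
\end{equation}
where $\mathcal{N}'$ acts on the spaces $V'$. Since $K'$ is the full stabilizer of a point in $U'(F)$, either $\mathcal{N}' = K'$, or $G$ is special orthogonal and the determinant identifies $\mathcal{N}'/K'$ with $\{\pm 1\}$.

The group $(\mathcal{N}_c \cap \GL(Y_c))/K_c$ is infinite cyclic and acts faithfully by translations on the corresponding line. Any other element of $\mathcal{N}_c$ acts by a reflection. We can therefore choose a coordinate on this line such that $\mathcal{N}_c / K_c$ is $\ZZ$ or $\ZZ \rtimes \{\pm 1\}$, with its standard action. Then
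\[
\cW^+ := \prod_c (\mathcal{N}_c / K_c) \wr S_{n_c}
\]
is of the form \eqref{eq:Wplus}.

If $G$ is not special orthogonal, or if $\mathcal{N}' \neq K'$, the projection $\cW(\rho^0) \to \cW^+$ is an isomorphism, and we set $d = 1$. In the remaining case, let $d$ be the character of $\cW^+$ induced by the determinant. It is trivial on translations and on permutations of the $Y_j$, and its kernel is $\cW(\rho^0)$.

\emph{Step 3: The cocycle.} The group $\mathcal{N}_c / K_c$ is $\ZZ$ or the free product $\ZZ/2 * \ZZ/2$. In both cases $H^2(\mathcal{N}_c / K_c, \CC^\times) = 0$, so $\rho_c$ extends to $\mathcal{N}_c$. Letting $S_{n_c}$ permute the tensor factors, we extend $\rho_c^{\boxtimes n_c}$ to the wreath product. Also, $\rho'$ extends to $\mathcal{N}'$, since $\mathcal{N}'/K'$ is cyclic. By \eqref{eq:wreath}, $\rho^0$ extends to $\mathcal{N}^+$, hence to $\mathcal{N}$. After rescaling the basis, we may therefore assume that $\mu = 1$.

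\emph{Step 4: The parameters.} Conjugation by $\mathcal{N}^+$ preserves the depth-zero data, up to moving $x_0$ inside $\cA$. Hence $\fH$ and $q$ are invariant under $\cW^+$. Extend $q$ by $1$ to the other reflecting hyperplanes of $\cW^+$. Since $W_{\mathrm{aff}} \subset \ker d$, Hypothesis \ref{hyp:d} holds.

Changing coordinates by an element of $\cW^+$, we may assume that $\alc$ lies in the chamber of $\fH$ containing $x_0$. The proposition now follows from Lemma \ref{lma:parameter one} and Theorem \ref{thm:AFMO} (ii) and (iii).
\end{proof}

\section{Representations without $K$-types of multiplicity one.} \label{sec:counter}

In this section, $\wt{G}$ is either $\GL_m(D)$ for a central division algebra $D$, or $\GSpin(V)$ for a quadratic space $V$ of odd dimension. Let $\nu : \wt{G} \to \mathbb{G}_m$ be the reduced norm or the similitude character, and let $G = \ker \nu$.

\subsection{Noncommuting self-twists.}

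Fix two characters $\eta_1, \eta_2$ of $F^\times$ of finite order.

\begin{definition}
Let $\zeta \in \CC^\times$. A representation $\lambda$ of a subgroup $H \subset \wt{G}(F)$ is \emph{$\zeta$-twisted} if there are invertible operators $A_1, A_2$ on its space such that
\[
A_i \lambda(h) = \eta_i(\nu(h))\, \lambda(h) A_i \quad (h \in H), \qquad A_1 A_2 = \zeta A_2 A_1.
\]
\end{definition}

This property is preserved by parabolic and compact induction: one lets $A_i$ send a function $f$ to $g \mapsto \eta_i(\nu(g))^{-1} A_i f(g)$. The scalars $\zeta$ multiply under external tensor products. By Schur's lemma, an irreducible admissible representation that is isomorphic to its twists by $\eta_1 \circ \nu$ and $\eta_2 \circ \nu$ is $\zeta$-twisted for some $\zeta$. If $\eta_1^e = 1$, then $A_1^e$ is a scalar, so $\zeta^e = 1$.

\begin{lemma} \label{lma:divisible}
Let $P$ be a parabolic subgroup of $\wt{G}$ with Levi factor $L$, and let $\lambda$ be an irreducible unitary supercuspidal representation of $L(F)$. Assume that:
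\begin{enumerate}
\item[(a)] the normalized induction $\Ind_P^{\wt{G}} \lambda$ is $\zeta$-twisted, where $\zeta$ has order $e$;
\item[(b)] $L(F)$ has a direct factor on which $\lambda$ acts by a character and $\nu$ maps onto $F^\times$.
\end{enumerate}
Then $G(F)$ has an irreducible tempered representation in which every irreducible representation of every compact open subgroup has multiplicity divisible by $e$.
\end{lemma}

\begin{proof}
Given an unramified character $\psi$ of $L(F)$, let $\pi_\psi = \Ind_P^{\wt{G}}(\lambda \otimes \psi)$. Let $\tau$ be an irreducible representation of a compact open subgroup $K \subset G(F)$. The space $\Hom_K(\tau, \pi_1)$ is finite-dimensional, since $\pi_1$ is admissible and has a central character. The operators $A_1$ and $A_2$ commute with $K$, hence act on this space. Taking determinants in $A_1 A_2 = \zeta A_2 A_1$, we see that $e$ divides its dimension.

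Unramified characters are trivial on compact subgroups. By Mackey's formula, $\pi_\psi|_K \cong \pi_1|_K$ for all $\psi$. It therefore suffices to find a unitary $\psi$ such that $\pi_\psi|_{G(F)}$ is irreducible.

The representation $\pi_\psi$ is irreducible for $\psi$ in a nonempty Zariski open set, see \cite[Section VI.8]{Ren10}. For such $\psi$, Clifford theory shows that its restriction to $G(F)$ is irreducible, unless $\pi_\psi \otimes (\xi \circ \nu) \cong \pi_\psi$ for some character $\xi \neq 1$ of $F^\times$. Central characters confine $\xi$ to a finite set. By uniqueness of the supercuspidal support, such an isomorphism implies that
\[
\lambda \otimes \psi \otimes (\xi \circ \nu) \cong w(\lambda \otimes \psi)
\]
for some $w$ in the Weyl group of $L$. The case $w = 1$ is excluded by (b). For $w \neq 1$, this condition confines $w(\psi) \psi^{-1}$ to a finite set, hence $\psi$ to a proper closed subset. We conclude because the unitary unramified characters are Zariski dense.
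\end{proof}

\subsection{Inner forms of special linear groups.} \label{subsec:SL}

Let $q_F = |k_F|$, and let $D$ have index $e \geq 2$ dividing $q_F - 1$. Let $\eta_1$ be unramified of order $e$. Let $\eta_2$ be trivial on $\varpi$ and inflated on the units from a character $\ol{\eta}$ of $k_F^\times$ of order $e$. They generate a group $\Xi$ of order $e^2$.

\begin{lemma} \label{lma:division}
There is an irreducible unitary depth-zero representation $\tau_D$ of $D^\times$ that is $\zeta$-twisted for some $\zeta$ of order $e$.
\end{lemma}

\begin{proof}
Let $k_D$ be the residue field of $D$. The character $\ol{\eta} \circ N_{k_D/k_F}$ is trivial on $k_F^\times$, hence equals $\vartheta^{q_F - 1}$ for some character $\vartheta$ of $k_D^\times$. The Galois conjugates of $\vartheta$ are its $e$ distinct twists by the powers of $\ol{\eta} \circ N_{k_D/k_F}$.

Extend $\vartheta$ to $F^\times \mathcal{O}_D^\times$ by $\vartheta(\varpi) = 1$, and let $\tau_D$ be its induction to $D^\times$. It is irreducible, and it is isomorphic to its twists by $\eta_1 \circ \Nrd$ and $\eta_2 \circ \Nrd$. Its restriction to $\mathcal{O}_D^\times$ is a sum of $e$ distinct characters. Up to a scalar, $A_1$ acts on the corresponding lines by the $e$ distinct $e$-th roots of unity, while $A_2$ permutes these lines transitively. Hence their commutator has order $e$.
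\end{proof}

\begin{proposition} \label{prop:SL}
The conclusion of Lemma \ref{lma:divisible} holds for $G = \SL_m(D)$ with $m = e^3 + 1$.
\end{proposition}

\begin{proof}
Let $\beta$ be the representation of $\GL_{e^2}(D)$ induced from the characters $\eta \circ \Nrd$, as $\eta$ runs over $\Xi$. It is irreducible by \cite{Tad90}, and twisting by $\Xi$ permutes the inducing characters. Hence $\beta$ is $\zeta'$-twisted for some $\zeta'$ with $\zeta'^e = 1$. Therefore $\tau_D \boxtimes \beta^{\boxtimes e}$ and its induction to $\GL_m(D)$ are $\zeta$-twisted. By induction in stages, Lemma \ref{lma:divisible} applies with $L(F) = (D^\times)^m$.
\end{proof}

\subsection{A split spin group.}

We now take $e = 2$, so $D$ is the quaternion division algebra and $\Xi$ is the group of all quadratic characters of $F^\times$. We transport $\tau_D$ to a split group by placing $D^\times$ inside a twisted Levi subgroup.

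\begin{lemma} \label{lma:GSpin7}
The split group $\GSpin_7(F)$ has a $(-1)$-twisted irreducible unitary supercuspidal representation $\lambda_0$.
\end{lemma}

\begin{proof}
Let $F_2/F$ be the unramified quadratic extension and let $F_4 = F_2(\sqrt{\varpi})$. This is the compositum of all quadratic extensions of $F$, so $N_{F_4/F}(F_4^\times) = F^{\times 2}$. Choose a unit $a \in F_2$ of norm $-1$, and let $V_2$ be $F_4$ with the quadratic form $\Tr_{F_2/F}(a N_{F_4/F_2}(x))$.

The form $Q(x) = \Tr_{F_2/F}(ax^2)$ on $F_2$ is unimodular, and it is anisotropic by our choice of $a$. Hence $V_2 = Q \oplus (-\varpi Q)$ is anisotropic of dimension $4$, and so it is isometric to $(D, \Nrd)$. Let $V_1$ be the space of pure quaternions with the form $-\Nrd$. Then $V = V_1 \oplus V_2$ is split of dimension $7$. Set $\wt{G} = \GSpin(V)$.

Let $T \subset \SO(V_2)$ be the torus of elements of norm $1$ in $F_4/F_2$, and let $\wt{T} \subset \GSpin(V_2)$ be its preimage. The centralizer of $T$ in $\SO(V)$ is $\SO(V_1) \times T$. Its preimage $G^0 \subset \wt{G}$ is a tame twisted Levi subgroup, and
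\[
G^0(F) = \left( D^\times \times \wt{T}(F) \right) / F^\times
\]
is compact modulo the center of $\wt{G}(F)$. The character $\nu$ equals $\Nrd$ on $D^\times$. The spinor norm of $x/\ol{x} \in T(F)$ is the class of $N_{F_4/F}(x)$, which is trivial. Hence both $\eta_i \circ \nu$ are trivial on $\wt{T}(F)$.

Choose a unit $b \in F_2$ such that the residue of $b^2$ does not lie in $k_F$. The conjugates $\pm \gamma_1, \pm \gamma_2$ of $b/\sqrt{\varpi}$ over $F$ are such that $\gamma_1$, $\gamma_2$ and $\gamma_1 \pm \gamma_2$ all have valuation $-\frac12$. Up to units, these are the values taken by the corresponding element of the dual Lie algebra on the coroots of $\wt{G}$ outside $G^0$. Let $\phi$ be a character of $T(F)$ of depth $\frac12$ represented by $b/\sqrt{\varpi}$. Its pullback to $G^0(F)$ satisfies condition \textbf{GE1} of \cite[Section 8]{Yu01}, and \textbf{GE2} follows because $p$ is odd.

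Let $\chi$ be a unitary depth-zero character of $\wt{T}(F)$ that agrees on $F^\times$ with the central character of $\tau_D$. Apply Yu's construction \cite{Yu01, Fin21b} to $G^0 \subset \wt{G}$, the depth-zero representation $\tau_D \boxtimes \chi$ and the character $\phi$. It yields an irreducible unitary supercuspidal representation
\[
\lambda_0 = \ind_{G^0(F) J_+}^{\wt{G}(F)} \left( (\tau_D \boxtimes \chi) \otimes \kappa \right),
\]
where $J_+$ is a pro-$p$ group acting trivially on $\tau_D \boxtimes \chi$, and $\kappa$ is built from $\phi$. The characters $\eta_i \circ \nu$ are trivial on $J_+$ and on $\wt{T}(F)$. Hence the operators of Lemma \ref{lma:division}, acting on the factor $\tau_D$, show that the inducing representation is $(-1)$-twisted. So is $\lambda_0$.
\end{proof}

\begin{proposition} \label{prop:Spin}
The conclusion of Lemma \ref{lma:divisible} holds for the split group $G = \Spin_{15}$ and $e = 2$.
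\end{proposition}

\begin{proof}
The group $\GSpin_{15}$ has a Levi subgroup $\GL_4 \times \GSpin_7$ on which $\nu(g, h) = \det(g) \nu(h)$. Let $\beta$ be the irreducible representation of $\GL_4(F)$ induced from the four characters in $\Xi$. Its Whittaker model is stable under multiplication by the functions $\eta_i \circ \det$, and these operators commute. Hence $\beta$ is $1$-twisted, and $\beta \boxtimes \lambda_0$ is $(-1)$-twisted. By induction in stages, Lemma \ref{lma:divisible} applies with $L = \GL_1^4 \times \GSpin_7$.
\end{proof}

\section{Compact subgroups and main result.} \label{sec:main}

\subsection{From idempotents to $K$-types.}

\begin{lemma} \label{lma:idempotent}
Let $K' \subset K$ be compact open subgroups of $G(F)$, let $\rho$ be an irreducible representation of $K'$ and let $\pi$ be an admissible representation of $G(F)$. Assume that some element of the Hecke algebra of $(K', \rho)$ is supported on $K$ and has rank one on $\Hom_{K'}(\rho, \pi)$. Then some irreducible representation of $K$ containing $\rho$ occurs exactly once in $\pi$.
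\end{lemma}

\begin{proof}
We have
\[
\Hom_{K'}(\rho, \pi) = \bigoplus_{\tau} \Hom_{K'}(\rho, \tau) \otimes \Hom_K(\tau, \pi),
\]
where $\tau$ runs over the irreducible representations of $K$. An element supported on $K$ acts through the first factors, say with ranks $r_\tau$. The result follows from $\sum_\tau r_\tau \dim \Hom_K(\tau, \pi) = 1$.
\end{proof}

\subsection{Statement of the main theorem.}

\begin{theorem} \label{thm:main}
Let $F$ be a finite extension of $\QQ_p$, with $p$ odd.
\begin{enumerate}
\item[(i)] Let $G$ be a classical group over $F$ satisfying Hypothesis \ref{hyp:p}, and let $\pi$ be an irreducible smooth representation of $G(F)$. There exist a maximal compact subgroup $K \subset G(F)$ and an irreducible representation $\tau$ of $K$ such that
\[
\dim \Hom_K(\tau, \pi) = 1,
\]
and such that every irreducible representation of $G(F)$ containing $\tau$ lies in the Bernstein component of $\pi$.
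\item[(ii)] Let $G$ be the split group $\Spin_{15}$ and $e = 2$, or let $G = \SL_{e^3+1}(D)$, where $D$ has index $e \geq 2$ dividing $|k_F| - 1$. There exists an irreducible tempered representation $\pi$ of $G(F)$ such that $e$ divides $\dim \Hom_K(\tau, \pi)$ for every compact open subgroup $K$ and every irreducible representation $\tau$ of $K$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (ii) is Propositions \ref{prop:SL} and \ref{prop:Spin}. For part (i), we use the notation of Proposition \ref{prop:classical}. For $x \in \alc \cap \cA_{\mathrm{gen}}$, the space $M = \Hom_{K_x}(\rho_x, \pi)$ is a simple right $\HH$-module that does not depend on $x$. We view it as a left module through the anti-involution $T_w \mapsto T_{w^{-1}}$, which preserves $\HH_{y_0}$ and $\HH_{y_1}$.

By Theorem \ref{thm:affine}, there are a point $y \in \{y_0, y_1\}$ and an idempotent of $\HH_y$ that has rank one on $M$. Choose $x \in \alc \cap \cA_{\mathrm{gen}}$ so close to $y$ that $y$ lies in the closure of the facet of $x$ in the building of $G$. Then the parahoric subgroup $G(F)_{x,0}$ fixes $y$. Since $K^0$ fixes all of $\cA$, we get $K_x \subset G(F)_y$.

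Any lift to $\mathcal{N}$ of an element of $\cW_y$ also fixes $y$. By Theorem \ref{thm:AFMO} (i), our idempotent is therefore supported on the compact group $G(F)_y$. Let $K$ be a maximal compact subgroup containing $G(F)_y$. Lemma \ref{lma:idempotent} provides an irreducible representation $\tau$ of $K$ that occurs exactly once in $\pi$ and contains $\rho_x$. The last assertion holds because $(K_x, \rho_x)$ is a type for the Bernstein component of $\pi$.
\end{proof}

\end{document}
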